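\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}[1][]{\par\smallskip\noindent{\bf Proof#1:} }{\hfill$\Box$\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cx}{\C^\times}
\newcommand{\g}{\mathfrak g}
\newcommand{\tor}{\mathfrak t}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
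\newcommand{\git}{/\!\!/}
\newcommand{\hkq}{/\!\!/\!\!/\!\!/}
\newcommand{\la}{\lambda}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Nonabelian hypertoric varieties and\smallskip\\
a new series of symplectic resolutions}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
To a symplectic representation $V$ of a connected reductive group $G$ we attach
the Hamiltonian reduction $M$ of $T^*(G/B)\times T^*(G/B)\times V$ by $G$.
For a torus this is a hypertoric variety. We show that in general a generic
deformation of $M$ is covered by affine hypertoric varieties, one for each
element of the Weyl group, and that $M$ is a conical symplectic resolution if
and only if the weights of $V$ are unimodular. For simple groups we list the
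unimodular representations, finding four classical families and four exceptional
cases. The seven-dimensional representation of $G_2$ then yields an infinite
series of conical symplectic resolutions lying outside all of the standard
families. Their cones are not Higgs branches, Coulomb branches, Slodowy varieties
or affine Grassmannian slices, nor are they transverse slices in products of
these, and the resolutions cannot be reached from such varieties by a torus
reduction.
\end{quote}
}
\bigskip

A hypertoric variety is determined by a symplectic representation of a torus and
a generic character. It is smooth exactly when the weights of the representation
are unimodular \cite{BD,HS}. Harada and Proudfoot \cite{HP} view these spaces as
the abelian case of a general construction, the {\em hyperk\"ahler analogue}
$T^*\C^n\hkq G$ of a quotient $\C^n\git G$. For nonabelian $G$, smoothness is
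much harder to arrange. Stability conditions come only from characters of $G$,
and when $G$ is semisimple and the representation is large, the quotient has no
symplectic resolution at all \cite{BS1}.

Smooth hypertoric varieties are among the first examples of {\em conical
symplectic resolutions}. These spaces now have a rich general theory, but the
supply of examples has remained small. The lists in \cite[\S2]{BPW} and
\cite{Kam} consist of resolutions of linear quotient singularities, hypertoric
varieties, quiver varieties, cotangent bundles of flag varieties and their Slodowy
slices, slices in affine Grassmannians, and Coulomb branches. More can be made from
these by forming products, passing to transverse slices, and reducing by tori.
New symplectic singularities continue to be found (see for example \cite{HKLS}),
and it is natural to ask whether every conical symplectic {\em resolution} comes
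from the standard families. Here we show that this is not the case.

The idea is to supply the missing stability parameters with flag varieties. In
Section \ref{construction} we take a connected reductive group $G$, a parabolic
subgroup $P$ and a symplectic representation $V$, and we form
$$M=\big(T^*(G/B)\times T^*(G/P)\times V\big)\hkq G.$$
In Section \ref{smooth} we prove that the hypertoric criterion survives
unchanged. If the weights of $V$ are unimodular, then $M$ is smooth and its
components are conical symplectic resolutions. For $P=B$ the converse holds, $M$
is connected, and a generic deformation of $M$ is glued from $|W|$ affine
hypertoric varieties, much as $G/B$ is glued from $|W|$ affine spaces. In Section
\ref{unimodular} we classify the unimodular representations of simple groups. The
exceptional cases are representations of $G_2$, $\mathrm{Spin}_7$, $\mathrm{PSp}_6$
and $\mathrm{SL}_6/\mu_3$, of dimensions $7$, $8$, $14$ and $20$. Section
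\ref{cone} describes the cone of $M$ when the multiplicity is large.

In Section \ref{new} we take $G=G_2$ and $V=\C^7\otimes\C^{2k}$, and prove our
main result, Theorem \ref{main}. For every $k\geq 22$, the variety $M$ is a
conical symplectic resolution of dimension $14k-4$ whose cone does not occur, even
as a transverse slice, in any product of linear Hamiltonian reductions, Coulomb
branches, affine Grassmannian slices, and covers of nilpotent orbits. Moreover $M$
is not a torus reduction of any resolution that does arise in this way. To our
knowledge these are the first such examples.

Several ingredients have a history. For products of general linear groups and
quiver representations, replacing a coadjoint orbit by a leg of a quiver is
Crawley-Boevey's device \cite{CB1}, and our varieties are then quiver varieties.
Nevins \cite{Ne} studied stability for Hamiltonian reduction by a Borel subgroup
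of $\mathrm{GL}_n$. Reductions of products of nilpotent cones with a representation
appear in physics, through the theories $T[G]$ of Gaiotto and Witten \cite{GW}.
We have not found the smoothness criterion, or its consequences outside type A, in
the literature.

\section{Reductions of double flag varieties}\label{construction}

By a {\em cone} we mean an affine variety whose coordinate ring is nonnegatively
graded, with only constants in degree zero. A {\em conical symplectic resolution}
is a smooth, connected, complex symplectic variety $M$ with an action of $\Cx$
scaling the form with weight 2, such that $M_0=\Spec\C[M]$ is a cone and
$M\to M_0$ is projective and birational.

Let $G$ be a connected complex reductive group of rank $r$, and let
$T\subseteq B\subseteq P$ be a maximal torus, a Borel subgroup and a parabolic
subgroup. We write $\Lambda$ for the character lattice of $T$, $W$ for the Weyl
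group, and $\B=G/B$. The roots of $B$ are positive. Fix a nondegenerate invariant
form $(\,,)$ on $\g$ that is rational and positive definite on cocharacters, and
use it to identify $\g^*$ with $\g$ and $\Lambda$ with a lattice in $\tor$. For
$x\in\g$ and a root $\alpha$, let $x_\alpha$ be the component of $x$ in the root
space.

Let $V$ be a faithful symplectic representation of $G$, with quadratic moment map
$\mu_V:V\to\g$, and let $\mu_T$ be the component of $\mu_V$ in $\tor$. Let
$\Sigma\subset\Lambda$ be the set of nonzero weights of $V$, which generates
$\Lambda$. We may write $V=V^T\oplus T^*\C^n$ in such a way that
$$\mu_T=\sum_{i=1}^n p_iq_i\,\sigma_i,\qquad\Sigma=\{\pm\sigma_1,\dots,\pm\sigma_n\},$$
where $p_i,q_i$ are the coordinates on $T^*\C^n$. We call $V$ {\em unimodular} if
every subset of $\Sigma$ that spans $\tor$ generates $\Lambda$. For $h\in T$, put
$\Sigma_h=\{\sigma\in\Sigma\mid\sigma(h)=1\}$. The set $\Sigma_h$ spans $\tor$ for
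only finitely many $h$, and $V$ is unimodular if and only if this happens only for
$h=1$.

Let $\n_P$ be the nilradical of the Lie algebra of $P$, and let $\fz_P\subseteq\tor$
be the center of its Levi subalgebra. The space
$\tilde\g_P=G\times_P(\fz_P\oplus\n_P)$ consists of pairs $(P',y)$, where $P'$ is
conjugate to $P$ and $y$ lies in the solvable radical of its Lie algebra. The
projection $\tilde\g_P\to\fz_P$ is a smooth family of symplectic varieties with
moment map $y$. Its fiber over $0$ is $T^*(G/P)$, and its fiber over an element
whose centralizer is the Levi subgroup is the adjoint orbit of that element. We
write $\tilde\g=\tilde\g_B$ and $\n=\n_B$. Define
$$\cZ=\big\{(B_1,x,P_2,y,v)\in\tilde\g\times\tilde\g_P\times V\;\big|\;x+y+\mu_V(v)=0\big\}.$$
This maps to $\fc=\tor\oplus\fz_P$, and we denote the fiber over $\la$ by $Z_\la$.

We say that $\la=(\la_1,\la_2)\in\fc$ is {\em generic} if $\la_1$ is regular, the
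centralizer of $\la_2$ is the Levi subgroup of $P$, and no element
$w_1\la_1+w_2\la_2$ with $w_1,w_2\in W$ lies in a proper subspace spanned by a
subset of $\Sigma$. This excludes finitely many hyperplanes. Fix a generic
$\theta=(\theta_1,\theta_2)$, where $\theta_1$ and $\theta_2$ are dominant
characters of $B$ and $P$. The line bundle
$$L=(G\times_B\C_{-\theta_1})\boxtimes(G\times_P\C_{-\theta_2})$$
is ample on $\B\times G/P$, and its pullback is ample on $\cZ$. We let
$\M=\cZ^{\sst}\git G$ be the corresponding GIT quotient, and $M_\la$ its fiber over
$\la\in\fc$. The central fiber
$$M=\big(T^*\B\times T^*(G/P)\times V\big)\hkq_\theta\,G$$
is the object of study. We reserve the symbol $M_0$ for its affinization.

Let $\Cx$ scale $v$ with weight 1, and $x$, $y$ and $\fc$ with weight 2. The
variety $\M$ is projective over the cone $(\g\oplus\g\oplus V\oplus\fc)\git G$.
Hence every $\Cx$-orbit in $\M$ has a limit, and the limit lies in $M$. In
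particular,
\begin{equation}\label{meets}
\text{every nonempty, closed, $\Cx$-invariant subset of $\M$ meets $M$.}
\end{equation}

\begin{example}
If $G$ is a torus, then $M$ is the hypertoric variety of $V$. If $G=\mathrm{GL}_n$,
$P=B$ and $V=T^*\Hom(\C^k,\C^n)$, then $M$ is the quiver variety of type $A_{2n-1}$
with dimension vector $(1,\dots,n,\dots,1)$ and a $k$-dimensional framing at the
middle vertex.
\end{example}

\begin{remark}
Suppose that $V=T^*N$. Then $M$ plays the role of a hyperk\"ahler analogue of
$X=(\B\times G/P\times N)\git G$. As in \cite[\S1]{HP}, it contains $T^*X$ as an
open subset when $V$ is unimodular, and scaling the cotangent fibers gives it a
residual circle action.
\end{remark}

\section{Smoothness and hypertoric charts}\label{smooth}

In this section we prove two theorems.

\begin{theorem}\label{resolution}
Suppose that $V$ is unimodular. Then $G$ acts freely on $\cZ^{\sst}$, and
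$\M\to\fc$ is a smooth family of symplectic varieties of dimension
$\dim V-2r-2\dim P/B$. Every connected component of $M$ is a conical symplectic
resolution.
\end{theorem}

\begin{theorem}\label{charts}
Suppose that $P=B$. For generic $\la$, the variety $M_\la$ is covered by open
subsets $U_w$, indexed by $w\in W$, with symplectic isomorphisms
$$U_w\cong\mu_T^{-1}(-w\la_1-\la_2)/T.$$
The variety $M$ is nonempty and connected, and it is smooth if and only if $V$ is
unimodular.
\end{theorem}

Both rest on the following lemma, which does not assume unimodularity.

\begin{lemma}\label{stabilizer}
Let $z=(B_1,x,P_2,y,v)\in\cZ$ be semistable, or let it lie over a generic point of
$\fc$. Then every semisimple element of $G$ fixing $z$ is conjugate to an element
$h\in T$ such that $\Sigma_h$ spans $\tor$.
\end{lemma}

\begin{pf}
Let $h$ be such an element. It lies in $B_1\cap P_2$, which is a connected solvable
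group containing a maximal torus of $G$. After conjugating, we may assume that
$h\in T\subseteq B_1\cap P_2$, so that $B_1=w_1Bw_1^{-1}$ and $P_2=w_2Pw_2^{-1}$
for some $w_1,w_2\in W$. Let $E$ be the span of $\Sigma_h$, and suppose that
$E\neq\tor$. Since $v\in V^h$, we have $\mu_T(v)\in E$. Moreover $v$ and $\mu_V(v)$
are fixed by the subtorus with Lie algebra $E^\perp$.

If $z$ lies over $\la$, then the $\tor$-component of $x+y+\mu_V(v)=0$ shows that
$w_1\la_1+w_2\la_2\in E$. So $\la$ is not generic.

Now put $\xi=w_1\theta_1+w_2\theta_2$, so that $T$ acts by $-\xi$ on the fiber of
$L$ at $(B_1,P_2)$. Let $\nu$ be a cocharacter that is a positive multiple of the
orthogonal projection of $\xi$ to $E^\perp$. Since $\xi\notin E$, we have
$(\nu,\xi)>0$. The cocharacter $\nu$ fixes $B_1$, $P_2$ and $v$. We claim that
$(\nu,\alpha)\geq0$ for every root $\alpha$ with $x_\alpha\neq0$ or
$y_\alpha\neq0$.

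Indeed, $h$ fixes $x$ and $y$, so $\alpha(h)=1$. The reflection $s_\alpha$
therefore fixes $h$ and preserves $E$, which means that $\alpha\in E$ or
$\alpha\in E^\perp$. In the first case $(\nu,\alpha)=0$. In the second case
$\mu_V(v)_\alpha=0$, so $x_\alpha=-y_\alpha\neq0$. Then $\alpha$ is a root of the
unipotent radicals of both $B_1$ and $P_2$, and hence $(\xi,\alpha)>0$. As
$\alpha\in E^\perp$, the number $(\nu,\alpha)$ is a positive multiple of
$(\xi,\alpha)$. This proves the claim.

Thus $\lim_{t\to0}\nu(t)z$ exists, and $\nu$ acts with negative weight on the fiber
of $L$ along this orbit. Every invariant section of a positive power of $L$ must
vanish at $z$, so $z$ is not semistable.
\end{pf}

\begin{corollary}\label{finite}
All orbits in $\cZ^{\sst}$ are closed in $\cZ^{\sst}$ and have finite stabilizers.
The stabilizers are trivial if $V$ is unimodular. For generic $\la$, every point of
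$Z_\la$ is semistable and $M_\la$ is affine.
\end{corollary}

\begin{pf}
The stabilizer of a closed orbit is reductive, and by Lemma \ref{stabilizer} it
contains no positive-dimensional torus. Hence it is finite. Every orbit has a closed
orbit in its closure, so all orbits are closed. Elements of finite groups are
semisimple, which gives the second statement. For generic $\la$, the variety $Z_\la$
is affine, and the same argument applies to all of its orbits. A closed orbit with
finite stabilizer carries a nonvanishing invariant section of a power of $L$, and
this extends to an invariant section on $Z_\la$.
\end{pf}

A moment map is submersive wherever the stabilizer is finite, so
$\cZ^{\sst}\to\fc$ is smooth. By Luna's slice theorem, $\M$ is locally isomorphic
over $\fc$ to $(\C^{2d}/\Gamma)\times\fc$, where $\Gamma$ is a stabilizer acting
symplectically on $\C^{2d}$.

\begin{lemma}\label{components}
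Let $\fc'\subseteq\fc$ be a linear subspace. Every connected component $\M'$ of
$\M|_{\fc'}$ surjects onto $\fc'$ and meets $M$ in a connected set.
\end{lemma}

\begin{pf}
The variety $\M'$ is normal and projective over a cone, so its affinization is a
cone. The fiber over the vertex is connected, lies in $M$, and contains the limit of
every $\Cx$-orbit. Hence $\M'\cap M$ is nonempty and connected. The image of $\M'$ in
$\fc'$ is open, $\Cx$-invariant, and contains $0$.
\end{pf}

\begin{pf}[ of \ref{resolution}]
The first two statements follow from Corollary \ref{finite} and symplectic reduction.
A component $M'$ of $M$ is smooth, symplectic and projective over a cone, so it
remains to show that $M'\to\Spec\C[M']$ is birational. This map has connected fibers,
and it suffices to see that it is generically finite.

Choose a generic $\la$, let $t$ be the coordinate on the line $\C\la$, and let $\M'$
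be the component of $\M|_{\C\la}$ containing $M'$. The affinization map
$\M'\to\mathcal Y$ is projective and surjective. By Corollary \ref{finite} it is finite
over $t\neq0$, so $\dim\mathcal Y=\dim M'+1$. By Lemma \ref{components}, $M'$ is the
whole fiber of $\M'$ over $t=0$. It therefore surjects onto the affine hypersurface
$\{t=0\}\subset\mathcal Y$, which has dimension $\dim M'$.
\end{pf}

\begin{pf}[ of \ref{charts}]
For generic $\la$, a point of $Z_\la$ is a triple $(x,y,v)$, with $x$ and $y$ in the
orbits of $\la_1$ and $\la_2$. Let $B^-$ be the Borel subgroup opposite to $B$. If
$x=\Ad_g(w\la_1)$, put $B_w(x)=gBg^{-1}$; these are the $|W|$ Borel subgroups
containing the centralizer of $x$. If $y=\Ad_g\la_2$, put $B^-(y)=gB^-g^{-1}$. Let
$U_w\subseteq M_\la$ be the locus where $B_w(x)$ and $B^-(y)$ are opposite. The big
cells centered at the fixed points of a maximal torus cover $\B$, so the sets $U_w$
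cover $M_\la$.

The group $G$ acts transitively on opposite pairs, with stabilizer $T$. Hence $U_w$ is
the quotient by $T$ of the set of triples with
$$x\in w\la_1+\n,\qquad y\in\la_2+\n^-,\qquad x+y+\mu_V(v)=0.$$
The components of the equation in $\n$ and $\n^-$ determine $x$ and $y$. What remains
is $\mu_T(v)=-w\la_1-\la_2$. The affine spaces $w\la_1+\n$ and $\la_2+\n^-$ are
Lagrangian in their orbits, so the resulting isomorphism is symplectic.

The solutions $(u_i)$ of $\sum u_i\sigma_i=-w\la_1-\la_2$ form a nonempty affine space.
By genericity, it lies in no coordinate hyperplane. The map $v\mapsto(p_iq_i)$ is flat,
and its fibers over points with nonzero coordinates are isomorphic to
$V^T\times(\Cx)^n$. It follows that $U_w$ is irreducible, and that its general point
has trivial stabilizer.

Next, let $\alpha$ be a simple root. For a triple as above, write $x=\Ad_u(w\la_1)$
with $u\in\exp\n$. Then $B_{s_\alpha w}(x)$ is the point $us_\alpha B$ of $\B$. It is
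opposite to $B^-$ exactly when the $\alpha$-coordinate of $u$ is nonzero, that is, when
$\mu_V(v)_\alpha\neq0$. Since $V$ is faithful, $\mu_V(v)_\alpha$ is a nonzero quadratic
form of nonzero weight. It involves none of the monomials $p_iq_i$, so its monomials
remain linearly independent on $V^T\times(\Cx)^n$. Therefore $U_w$ meets
$U_{s_\alpha w}$, and $M_\la$ is connected. By Lemma \ref{components}, $\M$ and $M$ are
nonempty and connected.

Finally, suppose that $\Sigma_h$ spans $\tor$ for some $h\neq1$. Then $\mu_T$ maps $V^h$
onto $\tor$, so some point of $U_w$ has a nontrivial stabilizer. By \eqref{meets}, some
point of $M$ has a stabilizer $\Gamma\neq1$. The general point of $\M$ has trivial
stabilizer, so $\Gamma$ acts faithfully on $\C^{2d}$. A symplectic group contains no
pseudoreflections, so $\C^{2d}/\Gamma$ is singular.
\end{pf}

\section{Unimodular representations}\label{unimodular}

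For a torus, unimodular representations correspond to regular matroids, with
multiplicities, and are plentiful. The symmetry under $W$ makes them scarce for a
simple group.

\begin{theorem}\label{list}
Suppose that $\g$ is simple. Then $V$ is unimodular if and only if there is a single
representation $U$ such that every nontrivial irreducible summand of $V$ is $U$ or
$U^*$, and $(G,U)$ is isomorphic to one of the classical pairs
$$(\mathrm{SL}_n,\C^n),\qquad(\mathrm{PGL}_n,\mathfrak{sl}_n),\qquad
(\mathrm{Sp}_{2n},\C^{2n}),\qquad(\mathrm{SO}_n,\C^n),$$
or to one of the exceptional pairs
$$(G_2,\C^7),\qquad(\mathrm{Spin}_7,\C^8),\qquad(\mathrm{PSp}_6,\Lambda^2_0\C^6),\qquad
(\mathrm{SL}_6/\mu_3,\Lambda^3\C^6).$$
\end{theorem}

\begin{pf}
We first check that these pairs are unimodular. For $\mathrm{Sp}_{2n}$ and
$\mathrm{SO}_n$, the nonzero weights form a basis up to sign. For $\mathrm{SL}_n$ and
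$\mathrm{Spin}_7$ they are, up to sign, $r+1$ vectors with sum zero. For
$\mathrm{PGL}_n$, $G_2$ and $\mathrm{PSp}_6$ they form root systems of types $A_{n-1}$,
$A_2$ and $A_3$, whose bases correspond to spanning trees of a complete graph. The
weights of $\Lambda^3\C^6$ are $\pm(f_i+f_j)$ for $1\leq i<j\leq5$, where the vectors
$f_i=e_i+\frac12e_6$ are independent. A basis of weights corresponds to a graph on five
vertices, each component of which has exactly one cycle, of odd length. There is room
for only one component, so every basis generates the lattice of integer combinations of
the $f_i$ with even sum.

Conversely, let $V$ be unimodular, so that every independent subset of $\Sigma$ extends
to a basis of $\Lambda$. Suppose that $\sigma\in\Sigma$ and
$\langle\sigma,\alpha^\vee\rangle\geq2$. Then $\sigma-2\alpha$ is a weight congruent to
$\sigma$ modulo $2\Lambda$, so the two cannot be independent. Hence $\sigma$ is a multiple
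of $\alpha$, and since $\sigma$ is primitive, $\sigma=\alpha$. It follows that every
element of $\Sigma$ is minuscule or a short root. (In the simply laced case we call all
roots short.) The nonzero weights of a nontrivial irreducible summand thus form a single
$W$-orbit. This orbit spans $\tor$, so it generates $\Lambda$.

By Heller's theorem \cite{He}, a unimodular system of rank $r$ has at most $r(r+1)/2$
pairs $\pm\sigma$. For short roots, this leaves $A_r$, $B_r$, $C_3$ and $G_2$. For
minuscule weights, it leaves the following, up to automorphisms: the defining
representations of the classical groups; $\Lambda^2\C^n$ and $\Lambda^3\C^6$; the spin
representations of $B_3$ and $B_4$; a half-spin representation of $D_6$; and the
$56$-dimensional representation of $E_7$. Here $\Lambda^2\C^4$ is the defining
representation of $\mathrm{SO}_6$. We rule out the four unwanted cases by exhibiting a
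weight with nonintegral coordinates in a basis of weights.
\begin{itemize}
\item For $\Lambda^2\C^n$ with $n\geq5$, use the basis $b_j=e_1+e_j$, $2\leq j\leq n$.
Then $e_2+e_3=b_2+b_3-\frac{2}{n-2}\sum b_j$.
\item For $E_7$, the restriction to the subgroup of type $A_7$ contains $\Lambda^2\C^8$,
and the previous case applies.
\item For $B_4$, the weights $\frac12(\pm1,\pm1,\pm1,\pm1)$ with an even number of minus
signs form an orthonormal basis up to sign. The other weights have coordinates
$\pm\frac12$.
\item For $D_6$, use the basis $b_i=\frac12(1,\dots,1)-e_i$. Then
$b_1+b_2+b_3-\frac12\sum b_i$ is a weight.
\end{itemize}
For a given root system, the surviving orbits generate different lattices unless they
agree up to sign. So only one pair $U,U^*$ can occur in $V$.
\end{pf}

\begin{example}
The argument for $\Lambda^3\C^6$ shows that $T^*\Lambda^2\C^5$ is a unimodular
representation of $\mathrm{GL}_5/\{\pm1\}$. In both cases the matroid of weights is
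$R_{10}$, the sporadic piece in Seymour's decomposition of regular matroids \cite{Se}.
\end{example}

\section{The cone at large multiplicity}\label{cone}

Fix a pair $(G,U)$ from Theorem \ref{list}. In this section we take $P=B$ and
$$N=\Hom(\C^k,U),\qquad V=N\oplus N^*,\qquad k>\dim U+\dim G.$$
By Theorems \ref{resolution} and \ref{charts}, $M$ is a conical symplectic resolution of
dimension $2k\dim U-2r$. Let $\N\subset\g$ be the nilpotent cone.

We will use two pieces of general theory. The first is Weinstein's splitting theorem
\cite{We}, whose proof by Hamiltonian flows does not require smoothness (compare
\cite{Ka1}). The analytic germ of a Poisson variety $Y$ at a point is the product of a
smooth symplectic germ and a Poisson germ $(S,s)$ whose bracket vanishes at $s$. The
second factor is unique up to isomorphism, and we call it a {\em slice} of $Y$. Its
cotangent space at $s$ is a Lie algebra, the {\em isotropy algebra} of the point.

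The second concerns deformations. A {\em conical deformation} of a conical symplectic
resolution $M'$ is a smooth family $\cR\to E$ of symplectic varieties over a vector
space, with central fiber $M'$. We require that the action of $\Cx$ extend, with weight 2
on $E$ and on the relative form, and that $\cR$ be projective over a cone. The class of
the form defines a linear {\em period map} $E\to H^2(M';\C)$.

\begin{theorem}[\cite{Na,Ka2}; see {\cite[\S2.1]{BPW}}]\label{deformation}
There is a conical deformation of $M'$ whose period map is the identity, and every conical
deformation is pulled back from it along its period map. Its fiber over the class of an
ample line bundle is affine.
\end{theorem}

\begin{proposition}\label{large}
The variety $M$ has the following properties.
\begin{enumerate}
\item[\rm(i)] We have $M_0=\{(x,y,v)\in\N\times\N\times V\mid x+y+\mu_V(v)=0\}\git G$. The
ring $\C[M_0]$ vanishes in degree one, and in degree two it is the Lie algebra $\fsp(V)^G$.
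\item[\rm(ii)] The germ of $\N\times\N$ at the origin is a slice of $M_0$, at points
arbitrarily close to the vertex.
\item[\rm(iii)] For every $\la\in\tor\oplus\tor$, some fiber of a projective map from
$M_\la$ to an affine variety is $\B_1\times\B_2$, where $\B_i\subseteq\B$ is the flag
variety of the centralizer of $\la_i$.
\item[\rm(iv)] The Kirwan map $H^i_G(\B\times\B;\Z)\to H^i(M;\Z)$ is an isomorphism for
$i\leq2(k-\dim U-\dim G)$, and $\Pic M=\Pic^G(\B\times\B)$. The period map of $\M$ is, up to
a scalar, the Kirwan isomorphism $\tor\oplus\tor\to H^2(M;\C)$.
\end{enumerate}
\end{proposition}

\begin{pf}
Write $v=(a,b)\in N\oplus N^*$, and let $N^\circ\subset N$ be the set of surjective maps. Its
complement has codimension $k-\dim U+1\geq\dim G+2$. As $G\subseteq\mathrm{SL}(U)$, the
maximal minors of $a$ are invariant, and $G$ acts freely on $N^\circ$ with orbits closed in
$N$. In particular all points of $\cZ$ with $a\in N^\circ$ are semistable. They define an open
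subset $\M^\circ\subseteq\M$, which is the preimage of an open subset of
$(\g\oplus\g\oplus V)\git G$. For $a\in N^\circ$, the linear map $b\mapsto\mu_V(a,b)$ is
surjective.

Trivialize the principal bundle $N^\circ\to N^\circ/G$ over a small analytic open set $D$. Over
$D$ we have $T^*N^\circ\cong T^*G\times T^*D$ as Hamiltonian $G$-manifolds. Hence
\begin{equation}\label{local}
\M^\circ|_D\cong\tilde\g\times\tilde\g\times T^*D,
\end{equation}
and the map to the affine quotient is the projection to $\g\times\g\times T^*D$. The fiber of
$M_\la$ over a point $(\la_1,\la_2,\ast)$ is $\B_1\times\B_2$, which proves (iii).

Let $Z'\subset\N\times\N\times V$ be the subscheme defined by $x+y+\mu_V(v)=0$. Recall that $\N$
is a normal complete intersection \cite{Ko}. The part of $Z'$ over $N^\circ$ is an affine bundle
over $\N\times\N\times N^\circ$, so it is normal and irreducible, of codimension $\dim G$. The
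rest has codimension at least $\dim G+2$ in $\N\times\N\times V$. Thus $Z'$ is an irreducible
complete intersection, and it is normal by Serre's criterion. The projective map
$M\to Z'\git G$ is birational by \eqref{local}, so $M_0=Z'\git G$. Since $V^G=0$ and $\g^G=0$,
the only invariant functions of degree one or two are the invariant quadratic forms on $V$, and
the equations impose no relation among them. This proves (i). Restricting \eqref{local} to the
central fiber, and scaling $a$ towards zero, gives (ii).

The variety $M^\circ=M\cap\M^\circ$ is the quotient by $G$ of a vector bundle over
$\B\times\B\times N^\circ$. Its complement in $M$ has codimension at least
$k-\dim U-\dim G+1\geq2$. This gives the statements in (iv) about cohomology and line bundles.
In particular, $H^2(M;\C)$ restricts isomorphically to the subvariety $\B\times\B$ of (iii). So
by \eqref{local}, the period map of $\M$ is that of $\tilde\g\times\tilde\g$.
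\end{pf}

\section{A new series of symplectic resolutions}\label{new}

Consider the following four kinds of Poisson varieties.
\begin{enumerate}
\item[(a)] {\em Higgs branches} $\mu^{-1}(0)\git K$, where $K$ is any reductive group, possibly
disconnected, acting linearly on a symplectic vector space; and their closed Poisson subvarieties.
\item[(b)] The {\em Coulomb branches} of \cite{BFN}, for any connected reductive group and any
representation.
\item[(c)] Transverse slices between spherical Schubert varieties in the affine Grassmannian of a
simple group.
\item[(d)] The varieties $\Spec\C[\tilde{\mathcal O}]$, where $\tilde{\mathcal O}$ is a finite cover
of a nilpotent orbit in a simple Lie algebra.
\end{enumerate}
We call a conical symplectic resolution {\em standard} if the slice of its cone at the vertex is a
slice of a finite product of such varieties.

All of the families named in the introduction are standard. Linear quotient singularities and
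hypertoric cones belong to (a). So does the cone of a quiver variety: it is the normalization of a
leaf closure, hence a finite quotient of a product of affine quiver varieties \cite{CB2,BS2}.
Cotangent bundles of flag varieties, and their Slodowy slices, come from (d).

Now let $M'$ be a conical symplectic resolution, with a Hamiltonian action of a torus $A$ commuting
with $\Cx$ and a homogeneous moment map $m:M'\to\fa^*$. Let $L'$ be an ample $A$-linearized line
bundle, and suppose that $A$ acts freely on $m^{-1}(0)^{\sst}$. We call the symplectic $\Cx$-variety
$m^{-1}(0)^{\sst}/A$ a {\em torus reduction} of $M'$.

\begin{theorem}\label{main}
Let $G=G_2$, $P=B$ and $V=\C^7\otimes\C^{2k}$, with $k\geq22$. Then $M$ is a conical symplectic
resolution of dimension $14k-4$ with $b_2(M)=4$. It is not standard, and it is not a torus reduction
of any standard conical symplectic resolution.
\end{theorem}

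We keep these hypotheses for the remainder of the paper. Since $k>7+14$, Proposition \ref{large}
applies. We have $\fsp(V)^G=\fsp_{2k}$, and since $G_2$ is simply connected,
$$\Pic M=H^2(M;\Z)=\Lambda\oplus\Lambda.$$

The proof compares two features of the slice $\N\times\N$ with the four kinds of varieties above. The
first feature is its isotropy algebra, which is $\g_2\oplus\g_2$.

\begin{lemma}\label{higgs}
No isotropy algebra of a variety of type {\rm(a)} has $\g_2$ as a quotient.
\end{lemma}

\begin{pf}
By the symplectic slice theorem \cite{Lo,Ma}, every slice of a Higgs branch is the germ at the origin
of another Higgs branch, attached to a reductive group $K'$ and a symplectic representation $V'$ with
no invariant vectors. A slice of a closed Poisson subvariety is a Poisson subgerm of this one. Its
isotropy algebra is therefore a quotient of $\mathfrak m/\mathfrak m^2$, where $\mathfrak m$ is the
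augmentation ideal of $\C[V']^{K'}$. This Lie algebra lives in degrees at least two, and the bracket
has degree $-2$, so the part in degrees at least three is a nilpotent ideal. The part in degree two is
$\fsp(V')^{K'}$. By Schur's lemma, this is a product of general linear, orthogonal and symplectic Lie
algebras.
\end{pf}

The second feature is monodromy. Let $Y$ be a normal variety, and let $S$ be a component of its
singular locus of codimension two. Suppose that at a general point of $S$, the variety $Y$ is the
product of a $D_4$ surface singularity and a smooth germ. The three outer curves of the minimal
resolution form a three-sheeted cover of a dense open subset of $S$. We say that $Y$ has {\em triality}
if, for some such $S$, the monodromy group of this cover is $S_3$. The nilpotent cone of $G_2$ has
triality along the subregular orbit \cite{Sl}. Loops in that orbit can be scaled into any neighborhood
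of the origin, so every normal variety having $\N\times\N$ as a slice has triality.

\begin{lemma}\label{triality}
Varieties of types {\rm(b)} and {\rm(c)} do not have triality. Neither do varieties of type {\rm(d)}
coming from a classical Lie algebra.
\end{lemma}

\begin{pf}
In case (c), all singularities in codimension two are of type A \cite{MOV}. In case (d), the simply
connected group has finitely many orbits on $Y$, and each is a finite cover of a nilpotent orbit. One
of them is dense in $S$. In the classical types, the fundamental group of a nilpotent orbit is cyclic
or a $2$-group \cite[6.1.6]{CM}, so no subgroup of it maps onto $S_3$.

Let $Y$ be the Coulomb branch of a group $K$ of rank $n$. We use the following facts from
\cite[\S\S3--6]{BFN}. The variety $Y$ is normal of dimension $2n$, and its smooth locus is symplectic.
There is a flat map $\varpi:Y\to\tor_K/W_K$ with Poisson commuting components, and $Y$ is smooth over
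the complement of the images of the root and weight hyperplanes. Over a general point of the image
$\Delta$ of one such hyperplane, $Y$ is \'etale locally the product of a smooth variety and a Coulomb
branch of rank one \cite[5.1 and 3(vii)]{BFN}. The latter is one of the surfaces
$$\xi\eta=\delta^j,\qquad\xi^2=\delta\eta^2-\delta^j,\qquad\xi^2=\delta\eta^2+\eta,$$
where $j\geq0$ and $\delta$ is a local equation for $\Delta$ \cite[4.1 and 6.9]{BFN}.

Let $S$ be as above. We claim that $\varpi(S)$ is dense in one of the divisors $\Delta$. Near a general
point of $S$, write $Y$ as the quotient of $\C^{2n}$ by the binary dihedral group of order $8$. The form
pulls back to a symplectic form, and the fixed locus $S$ is a symplectic submanifold. The map $\varpi$
lifts to an equidimensional map whose general fiber is Lagrangian. Every fiber is a limit of Lagrangian
cycles, and is therefore isotropic. So each fiber meets $S$ in dimension at most $n-1$. Hence
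$\dim\varpi(S)\geq n-1$, which proves the claim.

The only surface in the list with a $D_4$ singularity is $\xi^2=\delta(\eta-\delta)(\eta+\delta)$.
Blowing up the origin leaves three $A_1$ points, which correspond to the three outer curves. The strict
transform of $\{\delta=0\}$ passes through exactly one of them. Thus the globally defined hypersurface
$\varpi^{-1}(\Delta)$ singles out one outer curve over a dense open subset of $S$, and the monodromy
fixes this curve.
\end{pf}

To deal with products and with the exceptional Lie algebras, we use the action of $\mathrm{Sp}_{2k}$.

\begin{lemma}\label{product}
The germ of $M_0$ at the vertex is not a product of two Poisson germs of positive dimension.
\end{lemma}

\begin{pf}
We first show that the vertex is the only point fixed by $\mathrm{Sp}_{2k}$. By Proposition
\ref{large}(i), a fixed point corresponds to a closed $G$-orbit of triples $(x,y,v)$ that is preserved by
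$\mathrm{Sp}_{2k}$. If $v\neq0$, then the $\mathrm{Sp}_{2k}$-orbit of $v$ has dimension at least
$2k>\dim G$, which is impossible. So $v=0$ and $x=-y$ is nilpotent. Since the orbit is closed, $x=0$.

By Proposition \ref{large}(i) again, the bracket vanishes at the vertex, and the isotropy algebra there is
an extension of $\fsp_{2k}$ by a nilpotent ideal. Suppose that the germ is $(S_1,s_1)\times(S_2,s_2)$. Then
the isotropy algebra is a direct sum $\fl_1\oplus\fl_2$, and one summand, say $\fl_1$, is solvable. So
$\fsp_{2k}$ projects to zero in $\fl_1$. The Hamiltonian vector fields of $\fsp_{2k}$ are tangent to the
Poisson subgerm $S_1\times\{s_2\}$, and they act trivially on its cotangent space $\fl_1$. By complete
reducibility they act trivially on every finite-dimensional quotient of its local ring by a power of the
maximal ideal. Hence they vanish along $S_1\times\{s_2\}$, and $S_1$ is a point.
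\end{pf}

Torus reductions are excluded for a different reason: the group $G_2$ has no nonzero minuscule weight.

\begin{proposition}\label{torus}
If $M$ is a torus reduction of a conical symplectic resolution $M'$, then the germ of $M_0$ at the vertex is
a slice of $M'_0$.
\end{proposition}

\begin{pf}
Let $\kappa:\Hom(A,\Cx)\to\Pic M=\Lambda\oplus\Lambda$ be the Kirwan map. The main point is to show that
$\kappa=0$.

Let $\M'\to\C$ be the conical deformation of $M'$ with period map $t\mapsto t\,c_1(L')$. By Theorem
\ref{deformation}, its fiber $M'_1$ is affine. The action of $A$ extends to $\M'$ by universality. The line
bundle $L'$ extends as well \cite[\S2.1]{BPW}, and so does the moment map, because the fibers have $H^1=0$.
The GIT quotient $\cR=\M'^{\,\sst}\git A$ is projective over a cone, and $(t,m)$ maps it to $\C\oplus\fa^*$
with central fiber $M$. The locus in $\cR$ over which $A$ does not act freely is closed, $\Cx$-invariant and
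disjoint from $M$, so it is empty. Thus $\cR$ is a conical deformation of $M$. By the Duistermaat--Heckman
theorem, its period map has the form $(t,\zeta)\mapsto t\ell+\kappa(\zeta)$, up to a scalar that we absorb
into $\zeta$. Theorem \ref{deformation} and Proposition \ref{large}(iv) identify the fiber of $\cR$ over
$(1,\zeta)$ with $M_\la$, where
$$\la=(\la_1,\la_2)=\ell+\kappa(\zeta).$$

This fiber is projective over the affine variety $M'_1\git A$, and we can describe the fibers of this map.
By Luna's slice theorem, a fiber of $M'_1\to M'_1\git A$ has the form $A\times_{A'}C$, where $A'\subseteq A$
is a stabilizer and $C$ is the null cone of a representation of $A'$. Since $A'$ is diagonalizable, $C$ is a
union of invariant linear subspaces. Each irreducible component of a fiber of $M_\la\to M'_1\git A$ is
therefore the quotient of the semistable locus in a vector space by a free action of $A'$. Such a quotient is
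a toric variety, and its Picard group is generated by the characters of $A'$, hence by those of $A$.

The connected components of the fibers of a projective map from $M_\la$ to an affine variety do not depend on
the map. So Proposition \ref{large}(iii) shows that, for every $\zeta$,
\begin{equation}\label{toric}
\B_1\times\B_2\text{ is toric, and its Picard group is generated by the image of }\kappa.
\end{equation}
The flag variety of $G_2$ is not toric, so $\la_1\neq0$ for every $\zeta$. Hence the image of the first
component of $\kappa$ has rank at most one. Suppose that it is generated by $\chi\neq0$. As $\chi$ is not
minuscule, there is a root $\alpha$ with $\langle\chi,\alpha^\vee\rangle\geq2$. Choose $\zeta$ so that
$\langle\la_1,\alpha^\vee\rangle=0$. Since $\la_1\neq0$, the roots of its centralizer are $\pm\alpha$, and
$\B_1\cong\mathbb P^1$. Every line bundle in the image of $\kappa$ has degree divisible by
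$\langle\chi,\alpha^\vee\rangle$ on this curve, which contradicts \eqref{toric}. So the first component of
$\kappa$ vanishes, and by the same argument so does the second.

It follows that $\cR|_{t=0}$ is the trivial deformation $M\times\fa^*$, and that the principal $A$-bundle
$M'^{\,\sst}\to M\times\fa^*$ is trivial. Suppose that a subtorus $A''\subseteq A$ fixes a point of $M'_0$. It
then fixes a point of the projective fiber above it. On the fixed locus of $A''$ in $M'$, the moment map of
$A''$ is locally constant and homogeneous of weight 2, hence zero. Only finitely many stabilizers occur in
$M'_0$. So there is a complement of hyperplanes $\Omega\subseteq\fa^*$ over which all stabilizers in $M'_0$ are
finite. All orbits over $\Omega$ are then closed, and all points of $M'$ over $\Omega$ are semistable. Thus
$$m^{-1}(\Omega)\cong M\times\Omega\times A.$$
Passing to affinizations, we obtain an open subset of $M'_0$ isomorphic to $M_0\times\Omega\times A$. On this
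subset $A$ acts by translation, the moment map is the projection to $\Omega$, and each reduction is the Poisson
variety $M_0$. Splitting off the coordinates on $\Omega\times A$ exhibits the germ of $M_0$ at its vertex as a
slice.
\end{pf}

\begin{pf}[ of \ref{main}]
The first assertion follows from Theorems \ref{resolution}, \ref{charts} and \ref{list} and Proposition
\ref{large}. Suppose that $M$ is standard. A slice of a product is a product of slices. By Lemma \ref{product},
the germ of $M_0$ is therefore a slice of a single variety $Y$ of type (a), (b), (c) or (d). By Proposition
\ref{large}(ii), so is $\N\times\N$. Lemma \ref{higgs} rules out type (a). Lemma \ref{triality} rules out types
(b) and (c), and type (d) for classical Lie algebras. For an exceptional Lie algebra we have $\dim Y\leq240$,
whereas $\dim M_0\geq304$. So $M$ is not standard.

Suppose that $M$ is a torus reduction of $M'$. By Proposition \ref{torus}, the germ of $M_0$ is a slice of
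$M'_0$. Using the two $\Cx$-actions, we see that it occurs at points arbitrarily close to the vertex of $M'_0$.
If $M'$ were standard, then $M$ would be standard too.
\end{pf}

\begin{remark}
The smoothness of $M'$ matters in Proposition \ref{torus}. Bellamy and Gannon \cite{BG} show that $T^*\B$ is a
reduction by $T$ of the affine closure of the cotangent bundle of base affine space, which is singular in
general. The proof above shows why no such presentation of $M$ can start from a resolution.
\end{remark}

\begin{remark}
Theorem \ref{resolution} produces conical symplectic resolutions for every $k\geq1$ and for every pair in
Theorem \ref{list}. The bound $k\geq22$ is used only to keep the comparison with the standard families short. We
have not determined which of the smaller members of the $G_2$ series are standard, nor how the other three
exceptional series compare with the individual families (a)--(d).
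\end{remark}

\end{document}
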